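\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{asu}{Assumption}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Er}{\mathcal E}

\begin{document}

\title{Global entropy solutions of the radially symmetric non-isentropic Euler equations in a shell, near rest states with arbitrary entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a polytropic gas enclosed between two rigid concentric spheres or cylinders. Each entropy profile of bounded variation defines a state of rest. We prove that every small radial $BV$ perturbation of such a state generates an entropy solution for all time. The solution stays close to the rest state, and its total variation is bounded uniformly in time. Neither the thickness of the shell, nor the variation of the entropy, nor its jumps are assumed small. We also prove that the shocks die out and that the solution approaches a set of shock-free flows with frozen entropy. The main estimate bounds the entropy variation created by shocks in terms of the energy they dissipate.
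\end{abstract}

\begin{quote}
{\bf Keywords:} Non-isentropic Euler equations, radial symmetry, global entropy solutions, large entropy variation, front tracking.

{\bf MSC 2020:} 35L65, 35L67, 35Q31, 76N15.
\end{quote}

\section{Introduction}

The radially symmetric flow of a polytropic gas is governed by
\begin{equation}\label{1.1}
\begin{aligned}
(r^m\rho)_t+(r^m\rho u)_r&=0,\\
(r^m\rho u)_t+(r^m\rho u^2)_r+r^mp_r&=0,\\
(r^m\rho E)_t+\big(r^m(\rho E+p)u\big)_r&=0,
\end{aligned}
\end{equation}
where
\[
E=e+\frac{u^2}2,\qquad e=\frac{p}{(\gamma-1)\rho},\qquad p=\mathrm{const}\cdot\exp(S/c_v)\,\rho^\gamma .
\]
Here $\rho,u,p,e,S$ are the density, velocity, pressure, internal energy and entropy. The values $m=0,1,2$ correspond to plane, cylindrical and spherical symmetry. We consider \eqref{1.1} between two rigid walls,
\begin{equation}\label{1.2}
u(b_1,t)=u(b_2,t)=0 .
\end{equation}
For any constant $\bar p>0$ and any function $\bar S(r)$, the triple $(u,p,S)=(0,\bar p,\bar S)$ is a state of rest. We ask whether a small disturbance of this state produces a flow that exists for all time.

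Classical solutions are not enough for this purpose. Compression leads to gradient blowup, as shown by Lax \cite{Lax} for $2\times2$ systems and by Chen, Pan and Zhu \cite{CPZ} for strongly compressive non-isentropic flow. Without symmetry, Klainerman, Wang, Yang and Yu \cite{KWYY} recently proved shock formation for small compactly supported irrotational data. For radial supersonic expanding waves, Chen, El-Katri, Hu and Shen \cite{CEHS} introduced rarefaction and compression characters, and Chen, El-Katri and Hu \cite{CEH} extended them to variable entropy. In \cite{CEH}, rarefactive data on $[b_1,b_2]$ give a smooth solution in a bounded domain of determinacy, and strong compression gives a singularity. Both results require the entropy gradient to have a sign and to be small in terms of the size of the domain. They leave open what happens at later times.

Weak solutions can be continued past singularities, but the global theories apply in other regimes. Glimm's theorem \cite{G} needs small variation on the whole line, so that the waves eventually separate. Liu's extension to ducts \cite{Liu} needs all characteristic speeds to stay away from zero, which excludes a gas at rest. Compensated compactness gives global radial solutions of the isentropic system \cite{CP}. For confined waves, Glimm and Lax \cite{GL} proved global existence and decay of small periodic solutions of $2\times2$ systems.

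With variable entropy, confined sound waves are reflected resonantly by the entropy field \cite{MR}. For plane flow, Temple and Young \cite{TY96} obtained solutions of large variation on any given time interval, under a smallness condition on the amplitude that depends on the interval. Qu and Xin \cite{QX1} reached times of order $\eps^{-2}$ for periodic data within $\eps$ of a constant, and proved global existence for the weakly nonlinear model \cite{QX2}. Decay to rest is not expected. Computations by Shefter and Rosales \cite{SR} indicate convergence to shock-free oscillations, and time-periodic solutions near large entropy profiles are the subject of \cite{TY23}.

In this paper both the geometry and the entropy profile are of arbitrary size. This changes the problem. A sound wave that meets an entropy jump with reflection coefficient $q$ can have its total strength multiplied by $1+2|q|$, and it meets that jump again on every passage through the shell. The amplification is therefore of order one per unit time, however small the data are. In addition, shocks keep creating new entropy variation, which reflects more sound. Our results can be summarized as follows.
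\begin{itemize}
\item In any shell, a small $BV$ perturbation of any rest state with $\bar S\in BV$ generates a global entropy solution. It stays close to the rest state and has uniformly bounded variation (Theorem \ref{thm1}).
\item As $t\to\infty$ the shocks disappear, the entropy converges, and every limit flow has Lipschitz velocity and pressure (Theorem \ref{thm2}).
\end{itemize}

We cut the gas into short cells so that all large entropy jumps lie on cell boundaries. Inside a cell, rarefaction spreads before much of it is reflected, and steep compression must form a shock. These are analogues for weak solutions of the two halves of \cite{CEH}. We use them at every length scale. The cells are then coupled through the following sign property: at an entropy jump, one of the two outgoing waves is a \emph{positive} combination of the incoming ones. This lets us bound all steep waves by the dissipated energy, with no smallness of the jump.

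Several tools are classical. The spreading of rarefaction between backward characteristics is due to Glimm and Lax \cite{GL}; see also \cite{BC,Da}. The weight in Lemma \ref{width} is Lax's integrating factor \cite{Lax}. The cubic interaction estimates go back to \cite{GL,TY96}, and the fractional step to \cite{DH}. The way an entropy jump can change rarefaction into compression was analyzed in \cite{TY09}.

Section \ref{S2} gives the Lagrangian equations and the precise results. Section \ref{S3} constructs approximate solutions and estimates their interactions. Section \ref{S4} proves bounds that are uniform in time, and Section \ref{S5} deduces the theorems.

\section{The equations, assumptions and main results}\label{S2}

\subsection{The Lagrangian equations}

Let $v=1/\rho$. For a scale factor $\tau>0$, introduce the mass coordinate $x=\tau^{-1}\int_{b_1}^r s^m\rho\,ds$ and the new time $t/\tau$, again denoted by $t$. We take $\tau=1$ in the statements of the theorems. System \eqref{1.1} becomes
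\begin{equation}\label{2.1}
v_t-(au)_x=0,\qquad u_t+ap_x=0,\qquad E_t+(apu)_x=0
\end{equation}
on a fixed interval, with
\begin{equation}\label{2.2}
a=r^m,\qquad r^{m+1}=b_1^{m+1}+(m+1)\tau\int_0^xv\,dx',\qquad a_x=\kappa v,\qquad \kappa=\frac{m\tau}{r}.
\end{equation}
An \emph{entropy solution} is a function $U=(u,p,S)$ that is bounded in $BV$, is continuous in time with values in $L^1$, and has $p$ bounded away from zero. It must take the initial data, satisfy $u=0$ at the walls for a.e.\ $t$, and satisfy \eqref{2.1} and $S_t\ge0$ in distributions. The change of variables is bi-Lipschitz, so these are the entropy solutions of \eqref{1.1}, \eqref{1.2}; see \cite{W}.

With $\mathbf U=(v,u,E)$ and $F=(-u,p,pu)$, system \eqref{2.1} reads
\begin{equation}\label{2.3}
\mathbf U_t+aF(\mathbf U)_x=\kappa vu\,(1,0,-p).
\end{equation}
The flow of the source term changes $v$ and leaves $u$ and $S$ fixed. The characteristic speeds are $-ac$, $0$ and $ac$, where
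\[
c=c(p,S)=\sqrt{\gamma p/v}=c(\bar p,S)\,(p/\bar p)^{\frac{\gamma+1}{2\gamma}} .
\]
Waves of the families $1$ and $3$ are called \emph{acoustic}. Their strength is $\sigma=[u]$, the right value minus the left value. Thus $\sigma>0$ for a rarefaction and $\sigma<0$ for a shock. A contact has strength $\zeta=[S]$ and satisfies $[u]=[p]=0$. Write $z_\pm=\max\{\pm z,0\}$. Across a small acoustic wave,
\begin{equation}\label{2.4}
[p]=\mp c\sigma+O(\sigma^2),\qquad |[S]|\asymp\sigma_-^3,
\end{equation}
with the upper sign for family $1$. A shock raises the entropy of the gas that it crosses.

\subsection{The assumptions and main results}

We write $\|f\|_{BV}=\sup|f|+\TV f$.

\begin{asu}\label{asu1}
$m\ge0$, $\gamma>1$, $0<b_1<b_2<\infty$, $\bar p>0$, and $\bar S\in BV(b_1,b_2)$.
\end{asu}

\begin{asu}\label{asu2}
The initial data satisfy
$\|u_0\|_{BV}+\|p_0-\bar p\|_{BV}+\|S_0-\bar S\|_{BV}\le\eps$.
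\end{asu}

\begin{thm}\label{thm1}
Let Assumption \ref{asu1} hold. There are constants $\eps_0,\mathcal C>0$ such that, under Assumption \ref{asu2} with $0<\eps\le\eps_0$, problem \eqref{1.1}, \eqref{1.2} has an entropy solution for all $t\ge0$. In the mass coordinate it satisfies, for all $t\geq0$,
\begin{gather*}
\sup_x\big(|u|+|p-\bar p|\big)\le\mathcal C\eps^{2/3},\qquad \TV u(\cdot,t)+\TV p(\cdot,t)\le\mathcal C,\\
\|S(\cdot,t)-S(\cdot,0)\|_{BV}\le\mathcal C\eps^{4/3}.
\end{gather*}
\end{thm}

\begin{thm}\label{thm2}
For this solution there is a function $\omega(t)\ge0$ such that
\[
|u(x,t)-u(y,t)|+|p(x,t)-p(y,t)|\le\mathcal C|x-y|+\omega(t)
\]
for every $t$ and a.e.\ $x,y$, and
\[
\lim_{t\to\infty}\omega(t)=0,\qquad \int_0^\infty\omega^3\,dt\le\mathcal C\eps^{4/3}.
\]
Moreover, $S(\cdot,t)$ increases to a limit $S_\infty\in BV$. For any $t_n\to\infty$, a subsequence of $U(\cdot,t_n+\cdot)$ converges in $C_{\rm loc}(\mathbb R;L^1)$ to a solution $(u_*,p_*,S_\infty)$. This solution is defined for all $t\in\mathbb R$, and $u_*$ and $p_*$ are Lipschitz in $(x,t)$.
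\end{thm}

\begin{rem}
For $m=0$ both theorems also hold with periodic boundary conditions, for any periodic $\bar S$ of locally bounded variation. The proof is the same, with the walls omitted.
\end{rem}

\begin{rem}
The condition $b_1>0$ is essential to the method, since converging shocks do not stay weak near the origin. We do not claim that the variation of $(u,p)$ stays small, and we do not address uniqueness.
\end{rem}

\section{The approximate solutions and their interactions}\label{S3}

\subsection{Cells and parameters}

A constant is \emph{structural} if it depends only on the equation of state and on $m$, $b_1$, $b_2$, $\bar p$ and $\sup|\bar S|$. The letter $C$ and the symbol $O(\cdot)$ denote structural constants. We use a small structural parameter $\theta$, on which these constants do not depend. It is subject to finitely many smallness conditions, imposed as they appear.

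The measure $|D\bar S|$ has finitely many atoms larger than $\theta/4$. Take a partition of $[b_1,b_2]$ that contains these points and whose intervals have equal length up to a factor $2$. If it is fine enough and $\eps\le\theta/2$, then $S_0$ has variation at most $\theta$ on each open interval.

In the mass coordinate these intervals become $N$ fixed \emph{cells}. Their endpoints, including the walls, are called \emph{stations}. Choose $\tau$ so that the shortest cell has length $1$. Then all cells have length at most $C$, and $N\tau\le C$. By refining the partition we also have $\tau\le\theta$. The number $N$ does not depend on $\eps$. Put
\begin{equation}\label{3.1}
\delta=\theta^{-1}N^{1/3}\eps^{2/3},
\end{equation}
and take $\eps$ so small that $N\delta^2\le\theta^2$. In particular, $\delta\le\theta$ and $\eps\le\theta\delta$.

Fix a time horizon $T_*$. The time step $h$ is a negative power of $2$, small in terms of $\eps$ and $T_*$. The times $kh$ are the \emph{mesh times}. The symbol $o(1)$ refers to $h\to0$ with $\eps$ and $T_*$ fixed.

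\subsection{The scheme}

We use the front tracking algorithm of \cite[Chapter 7]{Br} and \cite{BJ} for the plane system $\mathbf U_t+F(\mathbf U)_y=0$. For piecewise constant data of small variation and any $\nu>0$, it gives a piecewise constant function with the following properties.
\begin{itemize}
\item There are finitely many fronts, and they interact two at a time.
\item Each front is a shock, a contact, a jump of size at most $\nu$ along a rarefaction curve, or a non-physical front with a fixed supersonic speed.
\item The speeds are correct up to $\nu$, and the non-physical fronts have total strength at most $\nu$.
\item An interaction is resolved in one of two ways. The accurate solver uses the exact Riemann solution, and splits an outgoing rarefaction into a fan only if no front of its family came in. The simplified solver keeps the incoming strengths, adding those of the same family, and puts the remainder into a non-physical front.
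\end{itemize}
We measure strengths by $\sigma$ and $\zeta$. Only acoustic speeds are perturbed to avoid coincidences, so contacts are exactly stationary.

Sample the data in each open cell to obtain piecewise constant data $U_0^h\to U_0$ in $L^1$. For $t<0$ put $(u,p,S)=(0,\bar p,S_0^h)$. At $t=0$, solve the Riemann problems inside the cells and apply stage (iii) below. Then repeat the following stages.
\begin{enumerate}
\item[(i)] \emph{Transport.} On $(kh,(k+1)h)$, freeze the functions $a$ and $\kappa$ computed from $v(\cdot,kh+)$ by \eqref{2.2}. The variable $y=\int dx/a$ turns $\mathbf U_t+aF_x=0$ into the plane system. Run front tracking in each cell separately, removing each front that reaches an end of the cell.
\item[(ii)] \emph{Source.} At time $(k+1)h$, replace $v$ by $v\exp(h\kappa^hu)$ and keep $u$ and $S$. Here $\kappa^h$ samples $\kappa$ on a grid with spacing between $h$ and $2h$ that avoids the fronts and stations. Apply the accurate solver at every jump inside the cells.
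\item[(iii)] \emph{Emission.} At each interior station, solve the Riemann problem for the two adjacent states. The $1$-wave enters the left cell and the $3$-wave enters the right cell. The contact stays at the station and is not counted as a front. At a wall, emit the single wave that restores $u=0$.
\end{enumerate}
There are finitely many steps up to time $T_*$. We can therefore choose the accuracy parameters so that all speed errors, all rarefaction fronts, and the total strength of non-physical fronts over all steps are at most $h^3$. We may assume that no interaction or removal occurs at a mesh time. The approximate solution is denoted simply by $U$.

\subsection{Interaction estimates}

An \emph{event} is an interaction or a Riemann problem inside a cell. Its \emph{production} in an acoustic family is the absolute difference between the sums of the outgoing and incoming strengths of that family. When two acoustic fronts meet, we denote their absolute strengths by $\alpha\le\beta$.

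\begin{lem}\label{inter}
Suppose that the states lie in a structural compact set and that all fronts are small. Then the following bounds hold, up to structural factors.
\begin{center}
\begin{tabular}{llll}
& event & production & change of contact strength\\ \hline
{\rm(a)} & two fronts of one acoustic family & $\alpha\beta^2$ & $\alpha\beta^2$\\
{\rm(b)} & a $1$-front and a $3$-front & $\alpha\beta^3$ & $\alpha\beta^3$\\
{\rm(c)} & an acoustic front and a contact & $|\sigma\zeta|$ & $|\sigma|^3|\zeta|$\\
{\rm(d)} & source stage at an acoustic front & $\theta h|\sigma|$ & $h|\sigma|^3$\\
{\rm(e)} & source stage at a jump of $\kappa^h$ & $\theta h^2$ & $h^6$
\end{tabular}
\end{center}
The source stage does not affect contacts. The remaining events are the initial Riemann problems and the resolution of non-physical fronts. Their total production is $O(\eps)$. They change the contact strengths, initially the jumps of $S_0^h$, by $O(\eps^3)$ in total.
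\end{lem}

\begin{proof}
Let $R_i(\sigma)$ be the flow along the $i$-rarefaction curves, parametrized by $u$. On each isentrope, $R_1$ and $R_3$ are translations in the Riemann invariants, so they commute. The wave curves have the form
\[
\Psi_i(\sigma)U=R_i(\sigma)U+\sigma_-^3\,G_i(\sigma,U)
\]
with $G_i$ smooth. Hence
\begin{align*}
\Psi_i(\sigma)\Psi_i(\sigma')U-\Psi_i(\sigma+\sigma')U&=O(\alpha\beta^2),\\
\Psi_1(\sigma)\Psi_3(\sigma')U-\Psi_3(\sigma')\Psi_1(\sigma)U&=O(\alpha\beta^3).
\end{align*}
The strengths in a Riemann problem are Lipschitz functions of the end states, so (a) and (b) follow.

The production in (c) is Glimm's estimate. In (d), the change of the strengths vanishes if $\sigma=0$ or $h\kappa^h=0$, and $|\kappa^h|\le C\theta$. In (e), the jump of $\kappa^h$ is $O(\theta h)$. For the last column in (c)--(e), note that the total jump of $S$ is unchanged by the event, while an acoustic wave carries an entropy jump equal to $\sigma_-^3$ times a smooth function.

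The source stage preserves $[u]=[p]=0$, and the simplified solver changes no strengths. The last assertions follow from Assumption \ref{asu2}, \eqref{2.4} and the choice of $h$.
\end{proof}

For the events (a)--(d), we call the entry in the last column the \emph{weight} of the event.

\section{Uniform estimates of the approximate solutions}\label{S4}

Let $B$ be a horizontal or vertical segment in the $(x,t)$-plane, lying over one closed cell. Its \emph{flux} $\Phi(B)$ is the total absolute strength of the acoustic fronts of that cell that cross $B$. A segment through an event is understood as either of its one-sided limits. Let $\bar\zeta(x)$ be the largest absolute strength attained by the contact at $x$, up to the time under consideration. In each cell $J$ fix a value $S_J$ of $S_0$, and put $c_J=c(\bar p,S_J)$.

For a large structural constant $K_0$, we shall prove
\begin{gather}
|u|+|p-\bar p|\le\delta,\qquad \Phi(B)\le K_0\delta\quad\text{if }|B|\le\delta,\label{H1}\\
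\sum_{x\in J}\bar\zeta(x)\le2\theta,\qquad |S-S_J|\le2\theta\quad\text{in each cell }J.\label{H2}
\end{gather}
The \emph{relaxed bounds} are the same inequalities with both right sides in \eqref{H1} replaced by $K_0^2\delta$, and both right sides in \eqref{H2} replaced by $3\theta$.

\begin{lem}\label{step}
If \eqref{H1} and \eqref{H2} hold for $t<kh$, then the scheme is defined and the relaxed bounds hold for $t<(k+1)h$.
\end{lem}

\begin{proof}
After the operations at time $kh$, each interval of length $3\delta$ in a cell carries acoustic strength at most $CK_0\delta$ and contact strength at most $3\theta$. This variation is small, and $h\ll\delta$. Front tracking and Glimm's estimates therefore apply in the trapezoids of determinacy of these intervals. Removing fronts only decreases Glimm's functional.

In each trapezoid the interaction potential is at most $CK_0\delta(K_0\delta+\theta)$. Hence the fluxes and the changes of $(u,p)$ are at most $CK_0\delta$, with $C$ independent of $K_0$. By Lemma \ref{inter}, the contact strengths change by at most $CK_0^3\delta^2\theta$ in each trapezoid. A cell is covered by $O(1/\delta)$ trapezoids. Finally, $S$ changes by at most $C(K_0\delta)^3$ at each point. The claim follows for $K_0$ large and $\theta$ small.
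\end{proof}

For the rest of this section, \emph{assume the relaxed bounds for $t<T$}, where $T\le T_*$ is a mesh time. We shall deduce \eqref{H1} and \eqref{H2} for $t<T$. Until $K_0$ is fixed, $C$ may depend on $K_0$, while $C_0$ denotes constants that do not. The relaxed bounds give
\begin{equation}\label{crude}
\Phi(B)\le C(|B|+\delta)\quad\text{for all segments }B,\qquad |\sigma|\le C\delta\quad\text{for all acoustic fronts}.
\end{equation}

\subsection{Energy and transmission at the stations}

\begin{lem}\label{energy}
For $t<T$,
\begin{equation}\label{en}
\int\big(u^2+(p-\bar p)^2\big)\,dx+\int_0^t\sum_{\rm shocks}|\sigma|^3\,dt'\le CN\eps^2=C(\theta\delta)^3 .
\end{equation}
Moreover, $a$ changes by $O(\delta h)$ from one step to the next.
\end{lem}

\begin{proof}
Let $H(S)=\min_v\,(e(v,S)+\bar pv)$. Then $H'>0$, and $E+\bar pv-H(S)$ is comparable to $u^2+(p-\bar p)^2$. During transport, the Rankine--Hugoniot conditions give
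\[
\frac d{dt}\int_J(E+\bar pv)\,dx=-a(p-\bar p)u\Big|_{\partial J}+\int_Ja_x(p-\bar p)u\,dx+O(h^3).
\]
In one step $U$ changes by $O(h)$ in $L^1(J)$. Since $a_x=\kappa v$ at the start of the step, the source stage cancels the time integral of the last integral up to $O(h^2)$.

The mismatch of $(u,p)$ at a station, and the value of $u$ at a wall, are bounded by $C$ times the strength that has arrived since the last mesh time. So the boundary terms contribute $O(h)$ per station and unit time. Thus $\int(E+\bar pv)\,dx$ is constant up to $o(1)$. By \eqref{2.4},
\[
\frac d{dt}\int H(S)\,dx\ge C^{-1}\sum_{\rm shocks}|\sigma|^3-O(h^3).
\]
Subtracting gives \eqref{en}. The same computation for $v$ shows that $\int_0^xv\,dx'$ changes by $O(N\delta h)$ in one step. The last assertion follows from \eqref{2.2} and $N\tau\le C$.
\end{proof}

A \emph{channel} is a cell together with an acoustic family. Its \emph{entrance} is the end where this family is emitted, and its \emph{exit} is the other end. For each channel we define two signed measures on the mesh times:
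\begin{itemize}
\item $\mu(\{kh\})$ is the sum of the strengths of the fronts that leave during $((k-1)h,kh)$;
\item $\mu'(\{kh\})$ is the strength of the wave emitted into the channel at time $kh$.
\end{itemize}
Their positive and negative parts are denoted by superscripts $\pm$.

\begin{lem}\label{station}
At an interior station between cells $L$ and $R$, let $q=(c_L-c_R)/(c_L+c_R)$. The arriving measures $\mu_3,\mu_1$ and the emitted measures $\mu_3',\mu_1'$ satisfy
\begin{equation}\label{st}
\mu_3'=(1+q)\mu_3+q\mu_1+\mathsf e_3,\qquad \mu_1'=-q\mu_3+(1-q)\mu_1+\mathsf e_1 .
\end{equation}
At a wall, $\mu'=\mu+\mathsf e$. At each mesh time the errors are at most $C\theta$ times the absolute acoustic strength that arrived in the preceding step, apart from remainders whose sum over all stations and times is $O(\eps)$. Also, $1-|q|\ge1/C_0$.
\end{lem}

\begin{proof}
After each emission, $u$ and $p$ match across the station. By \eqref{2.4}, the arrivals in the next step create the mismatch
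\[
[u]=\mu_3+\mu_1,\qquad [p]=c_L\mu_3-c_R\mu_1,
\]
up to $O(\theta)$ times their absolute strength. The source stage changes the mismatch by a relative amount $O(h)$. The emitted waves satisfy $\mu_3'+\mu_1'=[u]$ and $c_R\mu_3'-c_L\mu_1'=[p]$ with the same accuracy. Solving gives \eqref{st}. At a wall only the equation for $u$ is needed. The remainders come from the initial data and from non-physical fronts.
\end{proof}

\subsection{Tubes and their widths}

An \emph{$i$-path}, for $i=1,3$, is traced backward in time with the local speed $\mp ac$ and is not allowed to cross an $i$-front. If it runs into one, it follows that front, on the side from which it came, for as long as the local speed would carry it across. By the Lax inequalities, only fronts of strength $O(h^3)$ can be followed. So the speed of a path is always correct up to $O(h^3)$.

An event with incoming $i$-fronts has at most one outgoing $i$-front. A path through such an event keeps all of these fronts on the same side. A path ends at the entrance of its channel, possibly at a negative time. Paths may merge, but they do not cross.

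A \emph{tube} is the region between two $i$-paths drawn from the ends of a horizontal or vertical segment, called its \emph{top}. Its side on the entrance is its \emph{base}. We measure $x$ from the entrance. Let $g(x)$ be the length of the vertical section at $x$, and let $g^*=\max g$. We use only tubes in which the two paths are within time $1$ of each other somewhere. Such a tube lives for a time at most $C$.

For the $i$-fronts in a tube, define
\begin{itemize}
\item $s$, the sum of the strengths that enter through the base;
\item $M^+$, the sum of the positive ones among them;
\item $\eta$, the total production;
\item $M=2M^+-s+\eta$, the \emph{mass}.
\end{itemize}
If a path divides a new fan, each front of the fan is assigned to the tube that contains it. These four quantities are therefore additive when a tube is subdivided. On every section joining the two paths, the sum of the $i$-strengths differs from $s$ by at most $\eta$.

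A \emph{bundle} is either the set of $i$-fronts in a tube, or the set of all fronts of a channel during a time interval of length at most $C$. In the second case the mass is the absolute strength initially present, plus that emitted, plus the production.

\begin{lem}\label{bundle}
Consider a bundle of mass $M$.
\begin{enumerate}
\item[\rm(i)] Its fronts that cross a horizontal line, a vertical line, or a time translate of a path of the other family have total absolute strength at most $M$.
\item[\rm(ii)] For any $\lambda>0$, consider the events whose largest incoming acoustic front belongs to the bundle and has absolute strength in $(\lambda,2\lambda]$. Their total weight is at most $C\lambda^2M$.
\item[\rm(iii)] During a time interval of length at most $C$, each channel has mass at most $C$, and the events in each cell have total weight at most $C\delta^2$.
\end{enumerate}
\end{lem}

\begin{proof}
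The absolute strength on the upstream side of a curve in (i) grows only through entering fronts and production, and it drops by $|\sigma|$ at each crossing. This proves (i).

Consider the events of type (a). When the signs are opposite, an amount $2\alpha$ is cancelled, so these events have $\sum\alpha\le M/2$. For equal signs we use the sum $\sum\phi(|\sigma|)$ over the bundle, where
\[
\phi(z)=z\min\{z/\lambda,4\}.
\]
The function $\phi$ is superadditive and $8$-Lipschitz, so the sum never exceeds $4M$. Cancellation, production and departures lower it by at most $CM$ in total. Apart from production, no merger lowers it, and a merger with $\lambda<\beta\le2\lambda$ raises it by at least $2\alpha$. Hence these mergers have $\sum\alpha\le CM$, which gives (ii) for type (a). For types (c) and (d), part (i) gives $\sum|\sigma\zeta|\le3\theta M$ and $h\sum|\sigma|\le CM$.

For type (b), sum $|\sigma\sigma'|$ over the approaching pairs made of a front of the bundle and a front of the other acoustic family. This sum drops by $\alpha\beta$ at each crossing, and it grows only through entering fronts and production. Therefore
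\begin{equation}\label{cross}
\sum_{\rm(b)}\alpha\beta\le C(MV'+M'V).
\end{equation}
Here $M'$ is the mass of the other channel during the life of the bundle, and $V,V'$ are the largest total strengths present at one time.

First apply these estimates to the two whole channels of a cell, with masses $M_1,M_3$. By \eqref{crude}, $V,V'\le C$. Summing over dyadic $\lambda\le C\delta$ shows that the total weight is at most $C\delta^2(M_1+M_3)$. Lemma \ref{inter} and \eqref{crude} give
\[
M_1+M_3\le C+C\delta^2(M_1+M_3),
\]
and (iii) follows. For a general bundle we now have $M',V'\le C$ and $V\le M$ in \eqref{cross}, which completes (ii).
\end{proof}

The next lemma plays the role of the Riccati equation.

\begin{lem}\label{width}
For a tube, put $\Er=\eta+\delta(M+g^*)+h^3$. Whenever the vertical section at $x$ joins the two paths,
\begin{equation}\label{w}
g(x)=g(0)+A(x)s+O(\Er),
\end{equation}
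where $A(0)=0$ and $C_0^{-1}\le A'\le C_0$.
\end{lem}

\begin{proof}
By symmetry take $i=3$. Put
\[
n=\frac1{ac},\qquad W=(p/\bar p)^{\frac{\gamma+1}{4\gamma}},\qquad A'=\frac{\gamma+1}{2\gamma\bar p\,a},
\]
with $a$ evaluated on one of the paths in the last formula. Then $nW^2$ does not depend on $p$. Let $G(x)=\int W\,dt$, taken over the section. The function $G$ is continuous, because $p$ does not jump at contacts, and $G=(1+O(\delta))g$. Differentiation gives
\[
G'=\sum\big([nW]-n_*[W]\big)+O(h^3).
\]
The sum is over the discontinuities met by the section, $n_*$ is their slope $dt/dx$, and jumps are taken in the direction of increasing $t$. The terms are as follows.
\begin{itemize}
\item For a $3$-front, $n_*=n+O(|\sigma|+h^3)$ and $[p]=-c\sigma+O(\sigma^2)$. Its term is $W[n]+O(\delta|\sigma|)=A'\sigma+O(\delta|\sigma|)$.
\item For a $1$-front, $n_*=-n+O(|\sigma|+h^3)$. Its term is $W[n]+2n[W]+O(\delta|\sigma|)=O(\delta|\sigma|)$.
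\item A line $t=kh$ contributes $O(\delta h)$ if $k>0$, by Lemma \ref{energy}, and $O(\eps)$ if $k=0$.
\item The non-physical fronts contribute $O(h^3)$ in total.
\end{itemize}
Now integrate in $x$. The $3$-fronts give $A(x)s+O(\eta+\delta M)$. The tube is swept by time translates of one of its paths, over a range $g^*$. By Lemma \ref{bundle}(i) and (iii), the $1$-fronts therefore give $O(\delta g^*)$. Each of the $O(1/h)$ horizontal lines meets the tube in length at most $Cg^*$, so these lines give $O(\delta g^*)$ as well.
\end{proof}

We record two consequences. Let $I$ be a union of consecutive time steps with $|I|\le1$, and consider the tube whose top is $I$ on the exit. Subdivide it into tubes with tops of length $h$. Each of them has $g(0)\ge0$, so \eqref{w} gives $s\le C_0h+C\Er$ and $g^*\le C(h+M)$. Summing over them,
\begin{equation}\label{spread}
\mu^+(I)\le C_0|I|+C\big(\eta+\delta M+\delta|I|\big).
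\end{equation}

Next, consider any collection of tubes that do not overlap within a channel. Let $B_x$ and $B^k$ be the sections of their closed union by the vertical line at $x$ and by the line $t=kh$. Lemma \ref{inter} gives
\begin{equation}\label{prod}
\sum\eta\le C(P'+\eps)+C\sum_x\bar\zeta(x)\Phi(B_x)+C\theta h\sum_k\Phi(B^k)+C\theta\sum(g^*+h),
\end{equation}
where $P'$ is the total weight of the events in the union.

\subsection{Bounds on the amplitude and the flux}

\begin{prop}\label{amp}
There is a structural $K_0$ for which the relaxed bounds imply \eqref{H1}.
\end{prop}

\begin{proof}
Call a segment \emph{short} if its length is $O(\delta)$. For a single tube, \eqref{prod}, \eqref{crude} and Lemma \ref{bundle}(iii) give
\[
\eta\le C\theta(g^*+\delta),\qquad M\le C(g^*+\delta).
\]
If the top is short, then $|s|\le C\delta+\eta$, and \eqref{w} yields
\begin{equation}\label{short}
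g^*+M\le C\delta,\qquad \Er\le C\theta\delta .
\end{equation}

In a cell $J$ put
\[
w_1=\frac12\Big(u-\frac{p-\bar p}{c_J}\Big),\qquad w_3=\frac12\Big(u+\frac{p-\bar p}{c_J}\Big).
\]
By \eqref{2.4} and \eqref{crude}, the increment of $w_i$ from left to right along a short horizontal segment equals the sum of the $i$-strengths on it, up to $O(\theta\delta)$. On a short vertical segment the same holds up to sign.

\emph{Step 1: the middle of a cell.} Let $x<y$ be within $\delta$ of the midpoint of $J$. The tube of either family with top $[x,y]\times\{t\}$ reaches a distance at least $1/3$ from its entrance. Since $g(0)\ge0$, \eqref{w} and \eqref{short} give
\[
w_i(y,t)-w_i(x,t)\le C(y-x)+C\theta\delta .
\]
By \eqref{en}, the average of $|w_i|$ over any interval of length $\theta\delta$ is $O(\theta\delta)$. Compare the value at the midpoint with the averages over the two adjacent intervals of this length. We obtain $|w_i|\le C\theta\delta$ on the middle line of the cell, at all times.

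\emph{Step 2: the amplitude.} A tube with a short top on the exit crosses the middle line. Step 1 therefore gives $|\mu(I)|\le C\theta\delta$ for every short time interval $I$. By Lemma \ref{station}, also $|\mu'(I)|\le C\theta\delta$.

For any tube with a short top, $s$ equals such a quantity $\mu'(I)$ plus parts of at most two emitted fans. Hence
\begin{equation}\label{smalls}
|s|\le C\theta\delta .
\end{equation}
So $w_i$ oscillates by $O(\theta\delta)$ on every short horizontal segment. With \eqref{en}, this gives $|u|+|p-\bar p|\le C\theta\delta\le\delta$ everywhere.

\emph{Step 3: the flux.} For a short time interval $I$, \eqref{spread} and \eqref{short} give
\[
|\mu|(I)=2\mu^+(I)-\mu(I)\le C_0|I|+C\theta\delta .
\]
By Lemma \ref{station}, $|\mu'|(I)$ obeys a bound of the same form. If $|B|\le\delta$, then by \eqref{w} and \eqref{smalls} each of the two tubes with top $B$ has a base of length at most $C_0\delta+C\theta\delta$. Its mass is therefore at most $C_0\delta+C\theta\delta$. Thus $\Phi(B)\le C_0\delta+C\theta\delta$. Take $K_0\ge2C_0$, large enough for Lemma \ref{step}, and then take $\theta$ small.
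\end{proof}

From now on $K_0$ is fixed. In particular, $|\sigma|\le2\delta$ for all acoustic fronts.

\subsection{The variation of the entropy}

Let $P$ be the total weight of all events before time $T$. We must bound $P$ independently of $T$.

Let $K$ be a large structural power of $2$, to be chosen below. Constants $C_K$ may depend on $K$, while $C$ may not. The parameter $\theta$ is chosen after $K$.

Fix a dyadic scale $\ell$ with $h\le\ell\le\delta$. The time intervals $(k\ell,(k+1)\ell]\subset(0,T]$ are called \emph{windows}. The tubes whose tops are windows on the exits are the \emph{grid tubes}. A grid tube is called
\begin{itemize}
\item \emph{heavy} if $M+g^*>K\ell$;
\item \emph{thin} if it is not heavy and $\min g<\ell/K$;
\item \emph{good} otherwise.
\end{itemize}
Heavy and thin tubes are \emph{bad}. In each channel, the fronts outside the grid tubes lie in a \emph{terminal bundle}, after time $T-C$, of mass at most $C$. Define
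\begin{gather*}
X_\ell=N+\sum_{\rm bad}(M+g^*+\ell),\qquad D_\ell=\int_0^T\sum_{|\sigma|>\ell}|\sigma|\,dt,\\
R_\ell=D_\ell+\theta X_\ell+P+N,\qquad Y=\sum_\ell\ell^2X_\ell .
\end{gather*}

\begin{prop}\label{main}
We have $Y+P\le CN\delta^2$ once $K$ is fixed. Moreover, \eqref{H2} holds.
\end{prop}

\begin{proof}
A segment $B$ meets at most $C_K(|B|/\ell+1)$ good tubes, and each of them has mass at most $K\ell$. So if $B$ is a union of $n$ segments on one line in one cell, then
\begin{equation}\label{flux}
\Phi(B)\le C_K(|B|+n\ell)+\sum M,
\end{equation}
where the sum is over the bad tubes and terminal bundles that meet $B$.

Insert \eqref{flux} into \eqref{prod}. We use $\sum_{x\in J}\bar\zeta(x)\le3\theta$ and the fact that each tube meets $O(1/h)$ mesh times. For any collection of $n$ tubes that do not overlap within a channel, we obtain
\begin{equation}\label{err}
\sum\Er\le CR_\ell+C_K\theta\Big(\sum(M+g^*)+n\ell\Big).
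\end{equation}

Consider nonnegative measures $\xi$ on the mesh times, one for each member of some set of channels or stations. We call this family \emph{controlled} if there is a structural threshold $\Lambda$, \emph{independent of $K$}, such that for every $\ell$
\[
\sum_\xi\ \sum_{\text{windows }I}\big(\xi(I)-\Lambda\ell\big)_+\le C_KR_\ell .
\]
Sums and bounded multiples of controlled families are controlled, and so is any smaller family. If the sets $\Gamma_\xi$ consist of $n$ intervals in all, then
\begin{equation}\label{ctrl}
\sum_\xi\xi(\Gamma_\xi)\le C_KR_\ell+\Lambda\Big(\sum_\xi|\Gamma_\xi|+2n\ell\Big).
\end{equation}
Everything that arrives or is emitted at time $0$ or after time $T-C$ has total strength $O(N)$. It is covered by the term $N$ in $R_\ell$, and we ignore it below.

\medskip
\emph{Step 1: arriving rarefaction is controlled.} Consider the $n$ windows, over all channels, for which $\mu^+(I)>(C_0+1)\ell$, with $C_0$ from \eqref{spread}. Their grid tubes satisfy $\sum(M+g^*)\le X_\ell+Kn\ell$. By \eqref{spread} and \eqref{err},
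\[
\sum\mu^+(I)\le(C_0+C_K\theta)n\ell+C_KR_\ell .
\]
For small $\theta$, this shows that the measures $\mu^+$ are controlled.

The errors $|\mathsf e|$ of Lemma \ref{station} are also controlled. Indeed, a good grid tube contributes at most $CK\theta\ell\le\ell$ to its window. The bad tubes and the remainders contribute at most $C\theta X_\ell+C\eps$ in total.

\medskip
\emph{Step 2: steep compression forces shocks.} We claim that if $(\mu')^+$ is controlled on a set of channels, then so is $(\mu')^-$.

In each of these channels choose a vertical line $x=x_0$ at distance at least $1/2$ from the entrance, containing no event. By averaging over $x_0$, we can arrange that the fronts with $|\sigma|>\ell$ crossing the chosen lines have total absolute strength at most $CD_\ell$. Divide each line into segments of length at most $\ell$, each crossed by at most one front of the family. Call the tubes with these tops \emph{elementary}.

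Let $\Lambda'$ be a threshold to be determined, and consider the $n$ windows with $(\mu')^-(I)>\Lambda'\ell$. For each of them, take the elementary tubes that contain the first and the last front emitted during $I$. Take also the single tube formed by all elementary tubes strictly between these two. After removing repetitions we have at most $3n$ non-overlapping tubes. They contain all fronts emitted during the $n$ windows.

A tube of the second kind has $g(0)\le\ell$ and $g(x_0)\ge0$. By \eqref{w}, it has $s_-\le C(\ell+\Er)$. For a tube of the first kind, let $\sigma$ be the strength of the front on its top, or $0$ if there is none. Then $|s|\le|\sigma|+\eta$, and \eqref{w} gives $g(0)\le\ell+C|\sigma|+C\Er$. Summing over both kinds,
\[
\sum\big(s_-+g(0)\big)\le C\Big(n\ell+D_\ell+\sum\Er\Big).
\]
By the hypothesis and \eqref{ctrl},
\[
\sum M^+\le C_KR_\ell+C\Big(\sum g(0)+n\ell\Big).
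\]
Also $M\le2M^++s_-+\eta$, and $g^*\le g(0)+CM^++C\Er$ by \eqref{w}. Hence
\[
\sum(M+g^*)\le Cn\ell+C_KR_\ell+C\sum\Er .
\]
Use \eqref{err} and absorb the terms containing $C_K\theta$. This gives
\[
\sum(\mu')^-(I)\le\sum M\le C_1n\ell+C_KR_\ell,
\]
with $C_1$ independent of $K$ and $\Lambda'$. The choice $\Lambda'=C_1$ proves the claim.

\medskip
\emph{Step 3: all waves at the stations are controlled.} Consider the interior stations with $q\ge0$. Those with $q<0$ are their mirror images. Write $|\mathsf e|=|\mathsf e_1|+|\mathsf e_3|$. By Step 1, $\mu_1^+$, $\mu_3^+$ and $|\mathsf e|$ are controlled.

Both coefficients in the first equation of \eqref{st} are nonnegative, so
\[
(\mu_3')^+\le2\mu_3^++\mu_1^++|\mathsf e|.
\]
Thus $(\mu_3')^+$ is controlled, and by Step 2 so is $(\mu_3')^-$. The two equations of \eqref{st} now give, in this order,
\[
\mu_3^-\le(\mu_3')^-+\mu_1^++|\mathsf e|,\qquad (\mu_1')^+\le\mu_3^-+\mu_1^++|\mathsf e|.
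\]
So $\mu_3^-$ and $(\mu_1')^+$ are controlled. By Step 2 again, $(\mu_1')^-$ is controlled. Finally,
\[
(1-q)\mu_1^-\le(\mu_1')^-+\mu_3^-+|\mathsf e|
\]
controls $\mu_1^-$.

At a wall, $(\mu')^+\le\mu^++|\mathsf e|$ and $\mu^-\le(\mu')^-+|\mathsf e|$, so the same argument applies. We conclude that $|\mu|$ and $|\mu'|$ are controlled on all channels.

\medskip
\emph{Step 4: the bad tubes.} A grid tube with top $I$ has $s_-\le|\mu|(I)+\eta$. By \eqref{w}, it has $g^*\le\ell+Cs_-+C\Er$. For any $n$ grid tubes, $\sum M$ is at most $\sum\eta$ plus the $|\mu'|$-measure of their bases. Step 3, \eqref{ctrl} and \eqref{err} therefore give
\[
\sum(M+g^*)\le C_2n\ell+C_KR_\ell,
\]
with $C_2$ independent of $K$. If $K\ge2C_2$ and we apply this to the heavy tubes, the term $C_2n\ell$ is absorbed. Hence
\[
\sum_{\rm heavy}(M+g^*+\ell)\le C_KR_\ell .
\]

Now let $n$ be the number of thin tubes, and suppose $\ell\ge Kh$. In a thin tube, compare the exit with a point where $g<\ell/K$. By \eqref{w},
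\[
\ell\le\ell/K+Cs_++C\Er,
\]
and if $s>0$ then also $g(0)\le\ell/K+C\Er$. Apply \eqref{ctrl}, at the finer scale $\ell/K$, to the bases of the thin tubes with $s>0$. This gives
\[
\sum s_+\le C_KR_{\ell/K}+Cn\ell/K+C\sum\Er .
\]
Together with \eqref{err} we obtain
\[
n\ell\le(C/K+C_K\theta)\,n\ell+C_K(R_\ell+R_{\ell/K}).
\]
Fix $K$ large, and then take $\theta$ small. Each thin tube contributes at most $(K+1)\ell$ to $X_\ell$. We have proved
\begin{equation}\label{X}
X_\ell\le C_K(R_\ell+R_{\ell/K})\qquad\text{for }Kh\le\ell\le\delta .
\end{equation}
For $\ell<Kh$ we use the crude bound $X_\ell\le CN(T+1)$, which follows from \eqref{w} and Lemma \ref{bundle}(iii).

\medskip
\emph{Step 5: summation over the scales.} Now $K$ is structural, and we write $C$ for $C_K$. Every front with $|\sigma|>K\ell$ lies in a heavy tube or a terminal bundle. Apply Lemma \ref{bundle}(ii) with $\lambda=K\ell$ and sum over $\ell$. The fronts with $|\sigma|\le Kh$ contribute $O(h^2N(T+1))$. Hence
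\[
P\le CY+o(1).
\]
Fronts with $|\sigma|>h$ are shocks, so \eqref{en} gives
\[
\sum_\ell\ell^2D_\ell\le2\int_0^T\sum_{\rm shocks}|\sigma|^3\,dt\le CN\eps^2 .
\]
Multiply \eqref{X} by $\ell^2$ and sum. We find
\[
Y\le CN\eps^2+C\theta Y+C\delta^2(P+N)+o(1).
\]
Since $\theta$ and $\delta$ are small, $Y+P\le CN\delta^2$.

The same dyadic decomposition, with Lemma \ref{bundle}(i), shows that $\sum|\sigma|^3\le CY+o(1)$ for the fronts crossing any one horizontal or vertical line. With \eqref{2.4} and Lemma \ref{inter}, this gives
\begin{equation}\label{S}
\sup|S-S_0^h|+\sum_J\sum_{x\in J}\sup_t\big|\zeta(x,t)-[S_0^h](x)\big|+\sup_t\sum_{\rm shocks}|[S]|\le CN\delta^2 .
\end{equation}
Since $N\delta^2\le\theta^2$ and $S_0^h$ has variation at most $\theta$ in each cell, \eqref{H2} follows.
\end{proof}

\section{Proof of the theorems}\label{S5}

\subsection{Proof of Theorem \ref{thm1}}

The bounds \eqref{H1} and \eqref{H2} hold for $t<0$. By Lemma \ref{step}, Propositions \ref{amp} and \ref{main}, and induction on the mesh times, the scheme is defined up to $T_*$ for all small $h$. It satisfies \eqref{H1}, \eqref{H2} and \eqref{S}, with constants independent of $T_*$. In particular,
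\[
\TV u+\TV p\le CN,\qquad \|S(\cdot,t)-S_0^h\|_{BV}\le CN^2\delta^2,
\]
where the jumps at the stations are included. Also
\[
\|U(t)-U(t')\|_{L^1}\le CN(|t-t'|+h).
\]

Let $T_*\to\infty$ and $h\to0$ along a suitable sequence. By Helly's theorem, a subsequence converges in $L^1$, locally uniformly in time. The functions $a$ converge uniformly, and $a_x=\kappa v$ converges in $L^1$.

Repeat the computation of Lemma \ref{energy} for each component of \eqref{2.3}, multiplied by a test function. On a bounded time interval, the errors from the fronts, the splitting and the stations are $O(h)$. The value of $u$ at the walls tends to zero in $L^1_{\rm loc}(dt)$. Thus the limit satisfies \eqref{2.1} and the boundary conditions. The approximate entropy decreases only at non-physical fronts, so $S_t\ge0$ in the limit.

The estimates of the theorem follow from \eqref{3.1} and lower semicontinuity, since $N$ does not depend on $\eps$ and $\tau$ is comparable to $1/N$. \qed

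\subsection{Proof of Theorem \ref{thm2}}

Consider first an approximate solution, with $T$ the last mesh time up to $T_*$. For an integer $0\le j<T-C$, let $Y_j$ be the part of $Y$ that comes from bad tubes meeting the time interval $[j-1,j+2]$. Each tube lives for a bounded time, so
\[
\sum_jY_j\le CY\le CN\delta^2 .
\]
Let $t\in[j,j+1]$. Apply \eqref{flux} to the horizontal segments between two points $x$ and $y$. Apply it also to the last time step at each station between them, in order to bound the mismatch there. For every dyadic $\ell\in[h,\delta]$ we get
\[
|u(x,t)-u(y,t)|+|p(x,t)-p(y,t)|\le C|x-y|+C\big(\ell+Y_j/\ell^2\big).
\]
If $Y_j\le\delta^3$, choose $\ell$ comparable to $h+Y_j^{1/3}$. Otherwise use the amplitude bound in \eqref{H1}. In both cases the left side is at most $C|x-y|+C(h+Y_j^{1/3})$.

Pass to the limit along a subsequence on which every $Y_j$ converges, and put $\omega(t)=C\lim Y_j^{1/3}$ on $[j,j+1)$. By Fatou's lemma, $\sum_j\omega(j)^3\le CN\delta^2$. Undoing the scaling by $\tau$ gives the assertions about $\omega$.

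The entropy is nondecreasing in time and bounded in $BV$, so it converges in $L^1$ to some $S_\infty\in BV$. The translates $U(\cdot,t_n+\cdot)$ are bounded in $BV$ and uniformly Lipschitz in time with values in $L^1$. A subsequence therefore converges to a solution $(u_*,p_*,S_\infty)$ defined for all $t\in\mathbb R$.

Since $\omega\to0$, the functions $u_*$ and $p_*$ are Lipschitz in $x$, uniformly in $t$. By \eqref{2.1}, $\partial_tu_*$ and $\partial_tv_*$ are bounded. As $p_*=p(v_*,S_\infty(x))$, the derivative $\partial_tp_*$ is bounded too. Hence $u_*$ and $p_*$ are Lipschitz in $(x,t)$. \qed

\end{document}
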